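# The Ending Lamination Theorem by surgery and volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Ending Lamination Theorem for hyperbolic 3-manifolds with finitely generated fundamental group, allowing cusps and compressible ends. A surgery argument shows that two ends with the same lamination share an exiting sequence of pants decompositions of bounded length. A volume inequality, applied in both directions, then makes the two manifolds quasi-isometric. The proof uses no model manifold, curve complex or Teichmüller geodesic.

## 1. Introduction

Hyperbolic 3-manifolds here are complete and oriented, with finitely generated non-abelian fundamental group. We write $N^0$ for $N$ with its cusps removed. Each end of $N^0$ has an invariant, either a conformal structure or an ending lamination (see §2).

**Ending Lamination Theorem.** *Let $h:N_1^0\to N_2^0$ be an orientation-preserving homeomorphism that carries the invariant of each end to the invariant of the corresponding end. Then $h_*:\pi_1N_1\to\pi_1N_2$ is induced by an orientation-preserving isometry.*

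This is Thurston's conjecture, and Theorem 1.1 of Rees [Re]. Rees takes the invariants modulo homeomorphisms homotopic to the identity; these can be absorbed into $h$.

**Previous proofs.** Minsky [Mi] and Brock–Canary–Minsky [BCM] proved the theorem for incompressible ends and outlined the general case. They build a model manifold from the hierarchies of Masur and Minsky [MM], map it to $N$ by a Lipschitz map, and then make the map bilipschitz. Rees [Re] treats the general case with a model built from Teichmüller geodesics. Bowditch [Bow] gave a simplified proof of the general case, and Soma [So1] simplified the proof of the model theorem. In [So2], Soma gives a proof for incompressible ends that avoids the curve complex and uses smearing chains and bounded cohomology. Brock, Bromberg, Evans and Souto announced another approach.

**What is new.** We compare $N_1$ and $N_2$ directly. Let $E_1,E_2$ be corresponding degenerate ends.

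**Theorem A.** *There are pants decompositions $P_n$ of the end surface whose geodesic representatives have uniformly bounded length in both ends and exit both ends.*

This statement also follows from the length bounds in the proofs above. The new proof is a descent: one surgery halves the length of a curve, up to an additive constant, in both manifolds at once (§4).

**Theorem B.** *Let $F_s:N_1\to N_2$, for $2<s\le3$, be the natural maps defined in §6, which satisfy $|\operatorname{Jac}F_s|\le(s/2)^3$. Let $\bar E_1$ be $E_1$ together with the adjacent parts of the cusps. There is $C$ such that, for every compact $K\subset\bar E_1$,*
$$\limsup_{s\to2}\int_K\big((s/2)^3-\operatorname{Jac}F_s\big)\le C.$$

Theorem B gives Lipschitz bounds in both directions, and these are enough for a quasi-isometry (§7). This replaces the passage from Lipschitz to bilipschitz. We do not obtain a model manifold, or Theorems 1.2 and 1.3 of [Re].

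**Borrowed ideas.** Proposition 3.3 is a form of Thurston's efficiency of pleated surfaces [Th2]. Its counting step is related to Rees's proof of her short bridge arc lemma. The surgery resembles that of bicorn curves [PS], and Lemma 4.1 adapts an area argument of Thurston and Bonahon. The idea of deducing rigidity from a bounded difference of volumes is Soma's [So2]. The barycentre method is due to Douady–Earle [DE] and Besson–Courtois–Gallot [BCG]. The averaging in Lemma 6.3 is Gromov's amenability trick [Gr].

## 2. Background

Fix a small Margulis constant $\varepsilon_0$ and use it to define $N^0$. A *curve* is an essential non-peripheral simple closed curve. Besides textbook geometry of surfaces and of negative curvature, we use the following results. None depends on the theorem.

**(B1) Ends** [Ag, CG, Th1, Bon, Ca1]. The manifold $N^0$ has finitely many ends. Each has a neighbourhood $E=S^0\times[0,\infty)$, where $S^0$ is a finite-area hyperbolic surface $S$ with small cusps removed. The end is geometrically finite or degenerate.

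In the first case its invariant is the conformal structure at infinity. In the second case $S$ is not a pair of pants, and $E$ can be taken in the convex core. There are then curves on $S$ that are homotopic in $E$ to closed geodesics exiting the end. All projective limits of such sequences have the same support, the *ending lamination*. It is minimal and crosses every curve.

For a degenerate end, extend $E$ vertically into the cusps to get $\bar E=S\times[0,\infty)$. In upper half-space coordinates each added piece is
$$\{(z,y):\operatorname{Im}z\ge0,\ y\ge y_0\}/(z\sim z+1),$$
and the level $S\times t$ is $\operatorname{Im}z=t$. A sequence of sets *exits* if, for each $t$, it eventually lies in $S\times(t,\infty)$.

**(B2) Canary's branched cover** [Ca1]; see also [BCM, §1]. After shrinking, $\bar E$ embeds isometrically in a complete 3-manifold $M$ of pinched negative curvature. The embedding is a homotopy equivalence, and its image is closed with frontier $S\times0$. If $S$ is incompressible, $M$ is just the corresponding cover of $N$. By the relative core theorem [McC], only finitely many curves on $S$ are parabolic in $M$.

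**(B3)** [Ca2]. The injectivity radius is bounded above on the convex core of $N$.

**(B4) Sullivan rigidity** [Su]. A quasiconformal conjugacy between finitely generated Kleinian groups that is conformal on the domain of discontinuity is Möbius.

**(B5) Majorization** [Rs]. Given a closed geodesic polygon in a CAT$(-1)$ space, there is a convex polygon in $\mathbb H^2$, possibly degenerate, and a 1-Lipschitz map from it that takes its boundary to the given polygon, preserving arc length.

**(B6)** [Sc]. A compact subset of a cover of $S$ with finitely generated fundamental group embeds in an intermediate finite cover of $S$.

We also record two elementary facts about the universal covers of $M$ and $N$. Write $|g|_x=d(x,gx)$. A point $x$ is *$\eta$-thick* if $|g|_x\ge\eta$ for all $g\ne1$.

**(E1)** For each $R$ there is $\eta>0$ such that, if $g\ne1$, $|g|_x<\eta$ and $|g'|_x\le R$, then $g$ and $g'$ commute. Also, points within bounded distance of a uniformly thick point are uniformly thick.

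Indeed, if $|g|_x$ is tiny, then by pigeonhole some nontrivial power of $g$ moves all of $B(x,R)$ very little. This gives the second statement. For the first, apply the Margulis lemma to this power and its conjugate by $g'$.

**(E2)** In curvature $\le-1$, projection to a closed convex set $K$ divides lengths at distance $r$ from $K$ by at least $\cosh r$. This has two consequences.

- Projecting a loop to its closed geodesic sweeps out area at most the length of the loop.
- Suppose $K$ is $g$-invariant and $|g|\ge\eta$ on its frontier. If $|g|_x\le R$, then $d(x,K)\le C(R,\eta)$.

Equivariant lifts of maps are denoted by the same letters as the maps.

## 3. Realizing two curves at once

Fix a degenerate end and $M$ as in (B2). Until Theorem A is proved, rescale $M$ to have curvature $\le-1$. Let $\ell(\gamma)$ be the translation length of $\gamma$ and $\gamma^*$ its closed geodesic.

A *surface in $M$* is a 1-Lipschitz map $f:X\to M$ homotopic to the inclusion of $S$, where $X$ is a finite-area hyperbolic structure on $S$. Fix a sufficiently small $\varepsilon>0$. For primitive $\delta\in\pi_1S$ put
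$$R_\delta=\{x\in\tilde X:|\delta|_x<\varepsilon\}.$$
The non-empty sets $R_\delta$ are disjoint horodiscs and strips. A lift of a simple closed geodesic misses the horodiscs. If it meets a strip, it is the axis or crosses from side to side. Each point outside these sets is moved a bounded distance by two non-commuting elements.

Let $Z(f)$ be the image of the $\varepsilon$-thick part of $X$, together with the components of the $\varepsilon$-thin part of $M$ that contain images of strips. The next two lemmas are standard [Th1, Bon].

**Lemma 3.1.** *If the sets $Z(f_k)$ contain points that exit, then the sets $Z(f_k)$ exit.*

*Proof.* The set $Z(f)$ is a connected union of boundedly many pieces. Images of thick components have bounded diameter and are uniformly thick by (E1). The other pieces are non-peripheral thin components of $M$. Only finitely many of those meet a given level, and each meets $\bar E$ in a relatively compact set, since $E$ contains no cusp. So for each $t$ there is $t'>t$ such that no piece meets both $S\times t$ and $S\times t'$. Apply this along a chain of pieces. ∎

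**Lemma 3.2.** *Let $A$ be a non-empty multicurve with no parabolic component, and let $\beta$ be a curve. There is a surface $f:X\to M$ whose lift is isometric on each geodesic lift of $A$. Moreover, if a lift of $\beta$ crosses lifts $L,L'$ of $A$ consecutively, then $f$ is isometric on some geodesic asymptotic to both $L$ and $L'$.*

*Proof.* In each component $Y$ of $S\setminus A$, extend the isotopy classes of arcs of $\beta$ to an ideal triangulation. Send the vertices of the lifted triangulation equivariantly to fixed points of their stabilizers in $\partial\tilde M$. Distinct vertices go to distinct points. By (B5) and a limit, each resulting ideal triangle is spanned by a 1-Lipschitz map of a hyperbolic ideal triangle, isometric on the sides. Glue these triangles so that the maps agree.

A Busemann function at the image of a vertex restricts to Busemann functions on the edges at that vertex, and these agree across each triangle. So the holonomy around an end of $Y$ has the same translation length as the corresponding element has in $\tilde M$. The completion of $Y$ therefore has cusps at the punctures and geodesic boundary along $A$. By continuity, its lifted boundary lines map isometrically onto axes. Glue the completions along $A$ so that the maps agree. ∎

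**Proposition 3.3.** *Let $A,\beta,f$ be as above, with $A$ and $\beta$ in minimal position and $m=i(A,\beta)>0$. There is a map $f':A\cup\beta\to Z(f)$, homotopic in $M$ to the inclusion, such that*
$$\operatorname{length}f'(\beta)\le\ell(\beta)+Cm,\qquad \operatorname{length}f'(\gamma)\le\ell(\gamma)+1$$
*for each component $\gamma$ of $A$. The constant $C$ is independent of $A$ and $\beta$.*

*Proof.* Minimal position is unique up to isotopy, so take $A$ and $\beta$ geodesic on $X$. If $\beta$ has length at most $\varepsilon$, take $f'=f$. Otherwise let $b:\mathbb R\to\tilde X$ be a unit-speed lift of $\beta$.

*Step 1: straight intervals.* A segment of $b$ between consecutive lifts $L,L'$ of $A$ is one side of a quadrilateral. The other sides lie on $L$, $L'$ and the geodesic from Lemma 3.2. By thinness of quadrilaterals and convexity of distance, the segment splits into at most three intervals, each within distance 2 of a geodesic on which $f$ is isometric.

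This gives a periodic subdivision of $\mathbb R$ with at most $3m$ division points per period. Call a subinterval $[t_0,t_1]$ of one of its intervals *straight*. Then
$$d(fb(t_0),fb(t_1))\ge t_1-t_0-8.\tag{1}$$
By hyperbolicity there is a universal $D$ such that the point at distance $r$ along the chord $[fb(t_0),fb(t_1)]$ is within $D$ of $fb(t_0+r)$.

*Step 2: thin parts.* By (E1), choose $\eta<\varepsilon$ with the following property. Suppose a nontrivial power of a primitive $\delta$ moves $z\in\tilde M$ less than $\eta$. Then
$$d(f(x),z)\le D+1\ \Rightarrow\ x\in R_\delta,\qquad |g|_z\le\varepsilon+2\ \Rightarrow\ g\in\langle\delta\rangle.\tag{2}$$
Call $\delta$ *short* if $\ell(\delta)<\eta/2$. Call $z$ *deep* if a nontrivial power of a short primitive element moves it less than $\eta$. Points that are not deep are $\eta/2$-thick. For short $\delta$, call the open interval $b^{-1}(R_\delta)$ a *passage*.

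Whenever a passage contains division points, delete them and insert its two endpoints. There are now at most $6m$ division points per period, and no passage contains one. Each interval is straight or is the closure of a passage. Join the images of consecutive division points by chords.

The chord of a passage is deep except within bounded distance of its ends. Indeed, by (E2) its ends are within bounded distance of the convex set $\{|\delta|\le\eta/2\}$. So, away from its ends, the chord is within $\eta/8$ of that set.

*Step 3: pairing the sides.* Take the chords over $n$ periods and close them up by one geodesic, of length $n\ell(\beta)+o(n)$. This polygon has $k\le6mn+1$ sides. Majorize it by a convex polygon $\Pi\subset\mathbb H^2$, which has area at most $\pi k$.

From each point of $\partial\Pi$, follow the inward normal to the cut locus of $\partial\Pi$. These segments are disjoint. So the boundary points whose segments are longer than $1/2$ have total length at most $2\pi k$.

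The cut locus is a tree with at most $2k$ edges, each on the bisector of two sides. On each edge, the points within $1/2$ of $\partial\Pi$ form an interval. Reflection in the bisector exchanges the two projections of that interval to $\partial\Pi$. Hence the rest of the boundary splits into at most $3k$ pairs of intervals $I,I'$ on different sides. Each pair is matched by an isometry that reverses the boundary orientation and moves points at most 1. For degenerate $\Pi$ this conclusion is immediate.

*Step 4: if neither $I$ nor $I'$ is on the closing side, then $I$ has bounded length.* Regard both as segments in $\tilde M$.

Suppose one of them contains a point $z$ that is deep for $\delta$. Both chords pass within 1 of $z$. By (2), both parameter intervals meet the passage $b^{-1}(R_\delta)$. For the chord of a passage through $R_{\delta'}$, this uses $|\delta'|\le\varepsilon$ along the chord. But a passage meets only one interval of the subdivision. So $I$ and $I'$ contain no deep point.

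If either lies on the chord of a passage, Step 2 now bounds its length. Otherwise both chords are straight. Since the matching reverses orientation, matched points are within $D$ of $fb(t+r)$ and $fb(t'-r)$, for $0\le r\le|I|$ and fixed $t,t'$. The distances $d(b(t+r),b(t'-r))$ fill an interval of length $2|I|$. They all belong to
$$\mathcal D=\{d(x,x'):\ f(x),f(x')\text{ are }\eta'\text{-thick},\ d(f(x),f(x'))\le2D+1\},$$
where $\eta'>0$ comes from (E1).

The set $\mathcal D$ has bounded Lebesgue measure. To see this, note that points with $\eta'$-thick image are $\eta'$-thick in $\tilde X$. Since $X$ has fixed area, they are covered by the orbits of boundedly many unit balls $B(x_i,1)$, with each $f(x_i)$ $\eta'$-thick. By packing, only boundedly many triples $(i,j,g)$ satisfy $d(f(x_i),gf(x_j))\le2D+3$. Every element of $\mathcal D$ is within 2 of one of the corresponding numbers $d(x_i,gx_j)$. This bounds $|I|$.

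The intervals paired with the closing side have total length at most that of the closing side. Letting $n\to\infty$, we find that the chords in one period have total length at most $\ell(\beta)+Cm$.

*Step 5: the map.* Move each short component of $A$ to a boundary circle of its $\varepsilon$-collar. This keeps minimal position, and the circle has length at most 1. Put $f'=f$ on $A$ and on the straight intervals. By (1), each straight interval exceeds its chord by at most 8.

On a remaining passage that does not cross $A$, let $f'$ be the chord. On one that crosses $A$ exactly $j\ge1$ times, put $f'=f$. To estimate the latter, let $x,x'$ be its endpoints, and let $L$ be a lift of $A$ that it crosses. The line $L$ crosses $R_\delta$ from a point $y$ on the side of $x$ to a point $y'$ on the side of $x'$. Its translates by $\delta$ are disjoint, and $[x,x']$ crosses at most $j$ of them. So $d(x,y),d(x',y')\le j\varepsilon$. Since $f$ is isometric on $L$,
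$$d(x,x')\le d(f(x),f(x'))+4j\varepsilon.$$
The numbers $j$ sum to at most $m$ over a period, and the proposition follows. ∎

## 4. Common pants decompositions

Let $\|\beta\|$ denote geodesic length on the fixed surface $S$.

**Lemma 4.1.** *Suppose $\beta_k$ are curves and $\beta_k^*$ exit. Then $\|\beta_k\|\to\infty$ and $\ell(\beta_k)=o(\|\beta_k\|)$. If $\gamma_k$ are non-parabolic curves with $i(\gamma_k,\beta_k)=o(\|\beta_k\|)$, then $\gamma_k^*$ exit.*

*Proof.* The $\beta_k$ leave every finite set of curves, so $\|\beta_k\|\to\infty$. They have representatives of length $O(\|\beta_k\|)$ in the compact set $S^0\times0$, whose distance from $\beta_k^*$ tends to infinity. So (E2) gives $\ell(\beta_k)=o(\|\beta_k\|)$.

For those $k$ with $i(\gamma_k,\beta_k)=0$, apply Lemmas 3.2 and 3.1 to the multicurve $\gamma_k\cup\beta_k$. For the others, Proposition 3.3 gives a surface $f_k$ containing $\gamma_k^*$ and a loop $c_k\subset Z(f_k)$, homotopic to $\beta_k$, of length $o(\|\beta_k\|)$. By Lemma 3.1 it suffices to show that, for each $t$, the loop $c_k$ eventually meets $S\times(t,\infty)$.

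Suppose this fails along a subsequence. The annulus from $c_k$ to $\beta_k^*$ has area $o(\|\beta_k\|)$ by (E2). It meets almost every level between $t$ and $t+1$ in a set containing a loop homotopic to $\beta_k$. Any such loop has length at least $c\|\beta_k\|$ in the compact part of that level: count its crossings of the collars of a fixed filling family of curves. The coarea formula in $S^0\times[t,t+1]$ gives area at least $c'\|\beta_k\|$, a contradiction. ∎

**Lemma 4.2.** *Let $a,b$ be embedded geodesic arcs in $S$ that meet transversely in exactly three points. Suppose $b$ lies in a leaf of a compact geodesic lamination. Then some curve is homotopic to a loop in $a\cup b$ that traverses each edge at most twice.*

*Proof.* A regular neighbourhood of $a\cup b$ has Euler characteristic $-1$. If it is a one-holed torus, take a non-separating embedded cycle. If it is a pair of pants, one of its boundary loops works unless all three bound discs with at most one puncture.

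In that case, since $S$ is not a pair of pants, one of these discs contains $a\cup b$. Consider the three lifts of the leaf through the three intersection points on a lift of $a$. They are then translates of one another under a trivial or parabolic group. But they are disjoint and the middle one separates the other two. This is impossible for horizontal translates of a semicircle. ∎

Now let $E_1,E_2$ be corresponding degenerate ends. Identify their surfaces with $S$ using $h$, and let $\lambda$ be the common ending lamination. Let $M_1,M_2$ be given by (B2), and put $\Lambda=\ell_1+\ell_2$. Call a curve *parabolic* if it is parabolic in either $M_i$. There are finitely many such curves.

Apply Lemma 4.2 to a very short transversal $a$ of $\lambda$ and a leaf segment $b$. This shows that
$$\inf_\gamma i(\gamma,\mu)=0\quad\text{for every transverse measure }\mu\text{ on }\lambda.\tag{3}$$

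**Lemma 4.3.** *Some sequence of curves $\beta_k$ has geodesic representatives that exit both ends.*

*Proof.* For $i=1,2$, take curves $\alpha^i_j$ whose geodesics exit $E_i$, with $\alpha^i_j/\|\alpha^i_j\|\to\mu_i$. Both limits are measures on $\lambda$. By (3), choose $\beta_k$ with $i(\beta_k,\mu_1+\mu_2)\to0$. Since $\lambda$ crosses every curve, the $\beta_k$ are eventually non-parabolic. If $j(k)$ grows fast enough, then $i(\beta_k,\alpha^i_{j(k)})=o(\|\alpha^i_{j(k)}\|)$. Apply Lemma 4.1 in each $M_i$. ∎

**Proof of Theorem A.** Pass to a subsequence so that $\beta_k/\|\beta_k\|\to\mu$, a nonzero measure on $\lambda$. Put
$$m_k=\max(16,\Lambda(\beta_k))=o(\|\beta_k\|).$$
Let $A$ be a multicurve without parabolic components, with $m=i(A,\beta_k)\ge m_k$. Apply Proposition 3.3 in both manifolds to the same graph $A\cup\beta_k$. Give each edge a *weight*, the sum of the lengths of its two images. Each component $\gamma$ of $A$ has weight at most $\Lambda(\gamma)+2$. The curve $\beta_k$ has $m$ edges and weight at most $C_1m$, for a constant $C_1$.

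*One surgery.* Take $A$ to be a single curve $\gamma$. Some arc $b\subset\beta_k$ through 16 consecutive vertices has weight at most $16C_1$. These vertices cut $\gamma$ into 16 arcs. As $a$ ranges over the 16 unions of two adjacent arcs, the average of
$$\frac{\text{weight of }a}{\Lambda(\gamma)+2}+\frac{\text{number of edges of }a}{m}$$
is at most $1/4$. Choose $a$ for which both terms are at most $1/4$. Lemma 4.2 gives a curve $\gamma'$ with
$$\Lambda(\gamma')\le\tfrac12\Lambda(\gamma)+32C_1+1,\qquad i(\gamma',\beta_k)\le\tfrac12\,i(\gamma,\beta_k).\tag{4}$$
The second inequality holds because a loop in the graph that makes $j$ traversals of edges of $\gamma$ has intersection number at most $j$ with $\beta_k$.

*Descent.* By (3), fix a curve $\gamma_0$ with $i(\gamma_0,\mu)<i(\delta,\mu)$ for every parabolic curve $\delta$. For large $k$ the same inequalities hold with $\beta_k$ in place of $\mu$. Start at $\gamma_0$ and repeat the surgery until the intersection number with $\beta_k$ is less than $m_k$. Intersection numbers decrease, so no parabolic curve occurs. By (4) we reach a curve $\gamma_k$ with
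$$\Lambda(\gamma_k)\le\max(\Lambda(\gamma_0),\,64C_1+2),\qquad i(\gamma_k,\beta_k)=o(\|\beta_k\|).$$
By Lemma 4.1 its geodesics exit both ends.

*Completion.* All projective limits of the $\gamma_n$ are supported on $\lambda$. So for large $n$, the curve $\gamma_n$ crosses every parabolic curve. Fix such an $n$.

Let $A$ be a multicurve containing $\gamma_n$, and let $Y$ be a complementary component that is not a pair of pants. Let $A'\subset A$ consist of the curves adjacent to $Y$. Since $i(A',\mu)>0$, we can choose $k$ with $m=i(A',\beta_k)\ge m_k$.

In the graph $A'\cup\beta_k$, at least half of the edges of $\beta_k$ lie in $Y$. So one of these edges, $e$, has weight at most $2C_1$. Surgery of $\partial Y$ along $e$ yields a curve that is essential and non-peripheral in $Y$. It runs at most twice over each edge of $A'\cup e$, so its $\Lambda$-length is bounded in terms of $\Lambda(A)$. Add it to $A$.

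After boundedly many steps we have a pants decomposition $P_n\ni\gamma_n$ of uniformly bounded $\Lambda$-length. Its geodesics exit both ends by Lemmas 3.2 and 3.1. ∎

We now return to the hyperbolic metrics. Call a map $S\to\bar E_i$ *standard* if it is Lipschitz, is homotopic to the inclusion of $S\times0$, and has the form $(x,y)\mapsto(x+c,y)$ far into each cusp, where $c\in\mathbb C$. Any two standard maps are joined by a Lipschitz homotopy through standard maps.

Cut $S$ into annuli around $P_n$ and pairs of pants. Give each pair of pants a hyperbolic metric with boundary geodesics of length 1, agreeing with the metric of $S$ far into the cusps.

**Corollary 4.4.** *There are standard maps $f_i^n:S\to\bar E_i$, with exiting images and uniformly bounded area, such that:*

- *they are uniformly Lipschitz on the pairs of pants;*
- *on each annulus they consist of three homotopies: the projection of one boundary loop to the closed geodesic, a homotopy within that geodesic, and the reverse of the projection of the other boundary loop.*

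*Proof.* Take the surfaces $f:X\to M_i$ of Lemma 3.2 with $A=P_n$. The sets $Z(f)$ exit. Since $P_n$ has bounded length on $X$, the complement of its standard collars consists of pairs of pants uniformly bilipschitz to the chosen ones.

On each collar, replace $f$ by the three homotopies, in the same homotopy class relative to the boundary. In each cusp, straighten the image of a horocycle of fixed small length, and continue vertically. Apart from the vertical annuli, the new image is within bounded distance of $Z(f)$, by (E2). So the new images exit. The area bound also follows from (E2). ∎

## 5. Winding numbers

Let $f:S\to\bar E$ be standard, with image disjoint from $S\times0$. Let $u_f(x)$ be the algebraic intersection number of $f$ with the ray above $x$ in $S\times[0,\infty)$. We choose signs so that $u_f=1$ near $S\times0$. Then $u_f$ is the degree function of a standard homotopy from $S\times0$ to $f$, and is integrable.

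Since $f$ need not be embedded, $u_f$ may take negative values. Put $u_f^-=\max(-u_f,0)$.

**Lemma 5.1.** *The integral $\int u_f^-$ is bounded in terms of an upper bound $a_0$ for the area of $f$.*

*Proof.* By approximation and Fatou's lemma, assume that $f$ is piecewise smooth and in general position.

*Step 1.* Let $U$ be a component of the complement of the image on which $u_f=w\notin\{0,1\}$. We claim that $\pi_1U$ has cyclic image in $\pi_1S$.

Otherwise the image contains two elements with crossing axes. High powers of them generate the group of a one-holed torus. By (B6), after lifting everything to a finite cover of $S$, there are loops $a,b$ missing the image of $f$, on which $u_f=w$, with $[a]\cdot[b]\ne0$ in $S$. Put them in general position. Let $\mathcal A$ be the product annulus above $a$, and $\mathcal B$ the product annulus below $b$.

The 1-cycle $f^{-1}(\mathcal A)$ maps to $a$ with degree $\pm w$. Since $f$ is homotopic to the inclusion, its homology class is $\pm w[a]$. Likewise $f^{-1}(\mathcal B)$ has class $\pm(1-w)[b]$.

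The intersection number of these cycles equals, up to sign, that of $f$ with $\mathcal A\cap\mathcal B$. The latter is a finite union of oriented segments between $a$ and $b$. Both ends of each segment have winding number $w$, so $f$ meets each segment algebraically zero times. Thus $w(1-w)\,[a]\cdot[b]=0$, a contradiction.

*Step 2.* Such a component $U$ is relatively compact and lifts to a quotient of $\mathbb H^3$ by a cyclic or trivial group. There, the unit vector field pointing away from an axis or a parabolic point has divergence at least 2. Hence $2\operatorname{Vol}U\le\operatorname{Area}\partial U$. Summing over the components gives $\operatorname{Vol}\{u_f<0\}\le a_0$.

*Step 3.* We claim that every relatively compact region $V\subset N$ of volume at most $a_0$ satisfies
$$\operatorname{Vol}V\le C(a_0)\operatorname{Area}\partial V.\tag{5}$$
Let $N'$ be the $\varepsilon_0/2$-thick part, which is connected and non-compact. Consider the balls of radius $\varepsilon_0/4$ centred in $N'$. If $V$ fills at least half of one of them, then by continuity it fills exactly half of one. Then $\operatorname{Area}\partial V$ is bounded below, and (5) follows.

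Otherwise, sum the relative isoperimetric inequality over a cover by such balls with bounded overlap. This gives $\operatorname{Vol}(V\cap N')\le C\operatorname{Area}\partial V$. On the $\varepsilon_0$-thin part take the vector field of Step 2. Multiply it by a uniformly Lipschitz cutoff that is 1 off $N'$ and 0 on the $\varepsilon_0$-thick part. The divergence theorem gives
$$2\operatorname{Vol}(V\setminus N')\le\operatorname{Area}\partial V+C\operatorname{Vol}(V\cap N').$$
This proves (5).

Apply (5) to the regions $\{u_f\le-k\}$, $k\ge1$. Their volumes sum to $\int u_f^-$, and their boundary areas sum to at most $a_0$. ∎

## 6. The volume comparison

### Barycentres

Let $\mathbb S$ be the set of non-negative unit vectors in $L^2(\partial\mathbb H^3,d\theta)$, where $d\theta$ is the visual probability measure at an origin. Isometries act unitarily, by pushing forward the measure $\phi^2d\theta$. Let $B_\theta$ be the Busemann function vanishing at the origin.

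The *barycentre* $\operatorname{bar}\phi$ is the unique minimum of the proper, strictly convex function $\int B_\theta\,\phi^2d\theta$. It is equivariant and depends smoothly on $\phi$ [DE, BCG]. The map $\iota:\mathbb H^3\to\mathbb S$ given by $\iota(y)(\theta)=e^{-B_\theta(y)}$ is equivariant and 1-Lipschitz, and $\operatorname{bar}\iota(y)=y$. Put
$$\omega=\operatorname{bar}^*\mathrm{vol},\qquad H_\phi=\int\nabla B_\theta\otimes\nabla B_\theta\ \phi^2d\theta,$$
with gradients taken at $\operatorname{bar}\phi$. The matrix $H_\phi$ is positive and has trace 1.

**Lemma 6.1** (after [BCG]). *On orthonormal triples, $|\omega|\le3\sqrt3$. If $\|H_\phi\|\ge1/2$, the bound improves by the factor $80/81$. If $\|H_\phi\|\le3/4$, then $\|d\operatorname{bar}\|\le8$.*

*Proof.* The Hessian of $B_\theta$ is $I-\nabla B_\theta\otimes\nabla B_\theta$. Differentiating $\int\nabla B_\theta\,\phi^2d\theta=0$ gives
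$$(I-H)\,d\operatorname{bar}(\dot\phi)=-2\int\nabla B_\theta\ \phi\dot\phi\,d\theta.$$
By Cauchy–Schwarz,
$$\|d\operatorname{bar}\|\le\frac2{1-\|H\|},\qquad|\omega|\le\frac{8\sqrt{\det H}}{\det(I-H)}.$$
Let $e_2,e_3$ be the elementary symmetric functions of the eigenvalues of $H$. Then $\det(I-H)=e_2-e_3$, while $e_2\ge9e_3$ and $e_2^2\ge3e_3$. Hence $\det(I-H)\ge\frac89\sqrt{3e_3}$. If an eigenvalue $a$ is at least $1/2$, then $e_2/e_3\ge1/a+4/(1-a)\ge10$, and $\frac89$ improves to $\frac9{10}$. ∎

For $\phi_j\in\mathbb S$ and $\sum a_j^2=1$, define the *mixture*
$$\bigoplus_j a_j\phi_j=\Big(\sum_j a_j^2\phi_j^2\Big)^{1/2}\in\mathbb S.$$
For a Lipschitz map $\phi$ to $\mathbb S$, write $|d\phi|^2$ for the pulled-back quadratic form. The pointwise norm $L^2(\partial\mathbb H^3;\ell^2)\to L^2(\partial\mathbb H^3)$ is 1-Lipschitz, and $\langle\phi_j,d\phi_j\rangle=0$. Therefore
$$\Big|d\bigoplus_j a_j\phi_j\Big|^2\le\sum_j\big(da_j^2+a_j^2|d\phi_j|^2\big).\tag{6}$$
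To *mix from $\phi$ to $\psi$* is to follow the path $\cos(\pi t/2)\,\phi\oplus\sin(\pi t/2)\,\psi$, for $0\le t\le1$.

If points $p_j$ lie on one geodesic, then so does the barycentre of any mixture of the $\iota(p_j)$, by rotational symmetry.

### The natural maps

Identify both fundamental groups with $\Gamma$ using $h$, and take $\mathbb S$ over $\tilde N_2$. Choose points $o_i\in\tilde N_i$. For $2<s\le3$ and $x\in\tilde N_1$ put
$$w_g(x)=\big(\cosh d(x,go_1)\big)^{-s},\qquad a_g^2=\frac{w_g}{\sum_{g'\in\Gamma}w_{g'}},\qquad\Phi_s(x)=\bigoplus_{g\in\Gamma}a_g(x)\,\iota(go_2).$$
The sum converges because $s>2$. The *natural map* $F_s=\operatorname{bar}\circ\,\Phi_s$ is smooth and equivariant. Its *defect* is $D_s=(s/2)^3-\operatorname{Jac}F_s$.

**Lemma 6.2.** *The map $\Phi_s$ is $\frac32$-Lipschitz and $|\operatorname{Jac}F_s|\le(s/2)^3$, so $0\le D_s\le7$. If $\|dF_s(x)\|>12$, then $D_s\ge1/81$ on $B(x,1/120)$.*

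*Proof.* The quantity $4\sum|\nabla a_g|^2$ is the variance of $\nabla\log w_g$ for the probabilities $a_g^2$. So it is at most $s^2$. By (6), the form $|d\Phi_s|^2$ has trace at most $s^2/4$, and hence determinant at most $(s^2/12)^3$. Lemma 6.1 gives the Jacobian bound.

Follow a unit-speed path on which $\|H_{\Phi_s}\|\le3/4$. There $\|dF_s\|\le12$. In a parallel frame along the image path, the derivative of $H_{\Phi_s}$ has norm at most $2\|d\Phi_s\|+2\|dF_s\|\le27$. So if $\|H_{\Phi_s}\|\le1/2$ somewhere in $B(x,1/120)$, then $\|H_{\Phi_s(x)}\|\le3/4$ and $\|dF_s(x)\|\le12$. Otherwise the improved bound of Lemma 6.1 holds on the whole ball. ∎

### Signed volumes

Let $\pi_1S$ act on $\mathbb S$ through $\Gamma$. For equivariant Lipschitz maps $\phi,\psi:\tilde S\to\mathbb S$, define
$$V(\phi,\psi)=\int_{S\times[0,1]}G^*\omega,$$
where $G$ is any equivariant Lipschitz homotopy from $\phi$ to $\psi$. Mixing gives one such homotopy.

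The integral does not depend on $G$. To see this, mix from one homotopy to another, and apply Stokes' theorem on $S\times[0,1]^2$ with the cusps cut off along horocycles. Since $\omega$ is bounded, the faces over the horocycles contribute an amount that tends to zero with their length.

Thus $V(\phi,\psi)+V(\psi,\chi)=V(\phi,\chi)$. Using the mixing homotopy, Lemma 6.1 and (6) give
$$|V(\phi,\psi)|\le C\operatorname{Area}\big(S,\ |d\phi|^2+|d\psi|^2\big).\tag{7}$$

**Lemma 6.3.** *For the maps of Corollary 4.4, $|V(\Phi_sf_1^n,\iota f_2^n)|$ is bounded independently of $n$ and $s$.*

*Proof.* Drop the index $n$. The two maps may twist very differently along the annuli, so we pass through an intermediate map $\psi$.

Give a lifted annulus coordinates $(t,v)\in\mathbb R\times[0,5]$, in which its generator $\gamma$ acts by $t\mapsto t+1$. Reparametrizing in $v$ sweeps out no volume. So we may assume that $f_1$ is locally independent of $v$ outside $[2,3]$, and that $f_2$ performs its three homotopies on $[0,1]$, $[1,4]$ and $[4,5]$.

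Choose a point $p$ on the axis of $\gamma$ in $\tilde N_2$. For $0<\tau\le1$ put
$$\sigma(t)=\bigoplus_{j\in\mathbb Z}a_j(t)\,\iota(\gamma^jp),\qquad a_j(t)^2\ \text{proportional to}\ e^{-\tau|t-j|}.$$
This path is equivariant and $|d\sigma|^2\le\tau^2dt^2$.

Put $\psi=\iota f_2$ on the pairs of pants. On the annulus define it as follows, and extend equivariantly.

- For $0\le v\le1$, mix from $\iota f_2(t,0)$ to $\iota f_2(t,1)$.
- For $1\le v\le2$, mix from $\iota f_2(t,1)$ to $\sigma(t)$.
- For $2\le v\le3$, put $\psi=\sigma(t)$.
- For $3\le v\le5$, mix to $\iota f_2(t,4)$ and then to $\iota f_2(t,5)$.

Consider the barycentres along the mixing homotopy from $\psi$ to $\iota f_2$. On the pants they do not move. For $1\le v\le4$ they lie on the axis. For $v\le1$ they lie on the geodesic through $f_2(t,0)$ and $f_2(t,1)$, and they stay fixed if these points coincide. The range $v\ge4$ is symmetric. So they sweep out no volume, and $V(\psi,\iota f_2)=0$.

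The form $|d(\Phi_sf_1)|^2+|d\psi|^2$ is uniformly bounded on the pants and for $v\notin[2,3]$. For $v\in[2,3]$ it is at most $\frac94|df_1|^2+\tau^2dt^2$. As $\tau\to0$, the area of this last form tends to $\frac94$ times the area of $f_1$ on the annulus, which is uniformly bounded. Choose $\tau$ small, depending on $n$, and apply (7). ∎

**Proof of Theorem B.** Let $f_i^0$ be the inclusion of $S\times0$, and let $u_i$ be the winding number function of $f_i^n$. Since $h$ preserves orientation, we can orient $S$ so that both products $\bar E_i$ are positively oriented. The degree formula gives
$$V(\Phi_sf_1^0,\Phi_sf_1^n)=\int u_1\operatorname{Jac}F_s,\qquad V(\iota f_2^0,\iota f_2^n)=\int u_2.$$
The term $V(\Phi_sf_1^0,\iota f_2^0)$ is bounded by (7). So additivity and Lemma 6.3 give
$$\Big|\int u_1\operatorname{Jac}F_s-\int u_2\Big|\le C,$$
with $C$ independent of $n$ and $s$.

The hypotheses are symmetric in $N_1$ and $N_2$. Let $D'_s$ be the defect of the natural map in the opposite direction. Adding the two inequalities gives
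$$\int u_1D_s+\int u_2D'_s\le2C+\big((s/2)^3-1\big)\Big(\int u_1+\int u_2\Big).$$
Both defects lie in $[0,7]$. By Lemma 5.1, the integrals $\int u_i^-$ are bounded independently of $n$. Given a compact $K\subset\bar E_1$, fix $n$ so large that $u_1=1$ on $K$. Then
$$\int_KD_s\le C'+\big((s/2)^3-1\big)\Big(\int u_1+\int u_2\Big),$$
with $C'$ independent of $K$, $n$ and $s$. Let $s\to2$. ∎

From now on *thick* means $\varepsilon_0$-thick.

**Corollary 6.4.** *For each $R$ there is $R'$ with the following property. For every thick $x\in\tilde N_1$ over $E_1$ there is $y\in\tilde N_2$ such that, for all $g\in\Gamma$,*
$$|g|_x\le R\ \Rightarrow\ |g|_y\le R'.$$

*Proof.* Choose $s_k\to2$ so that $D_{s_k}$ converges weak-$*$ in $L^\infty(N_1)$ to a function $D_\infty\ge0$. By Theorem B, $D_\infty$ is integrable on $\bar E_1$. So its integral over the image of $B(x,R+1)$ tends to zero as $x$ exits.

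By (E1), each ball of radius $1/120$ centred in $B(x,R)$ projects to a set of volume at least $c(R)>0$. By Lemma 6.2, if $x$ is far enough out, then $\|dF_{s_k}\|\le12$ on $B(x,R)$ for all large $k$. Take $y=F_{s_k}(x)$.

The remaining points $x$ lie over a compact set. For them take $y=F_3(x)$. ∎

## 7. Proof of the Ending Lamination Theorem

### Geometrically finite ends

Let $W_i$ be $N_i^0$ with the neighbourhoods of its degenerate ends removed. We may assume that $h(W_1)=W_2$.

A neighbourhood of a geometrically finite end, with its conformal boundary attached, consists of a compact product and one slab
$$\{\operatorname{Im}z\ge c,\ 0\le y\le y_0\}/(z\sim z+1)$$
for each puncture. By hypothesis there is a conformal map $\varphi$ between the conformal boundaries in the isotopy class given by $h$. Near a puncture, $\varphi(z)=z+c'+O(e^{2\pi iz})$.

Isotope $h$ to a diffeomorphism that extends diffeomorphically over the conformal boundaries by $\varphi$, and equals $(z,y)\mapsto(\varphi(z),y)$ on the slabs. Then $h$ is bilipschitz on $W_1$. On the slabs this follows from the formula. On the rest, each hyperbolic metric is a smooth metric on a compact manifold divided by the square of a boundary defining function.

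Extend $h$ vertically over the cusps. Its derivative is then bounded on each neighbourhood of $W_1$ of finite radius, and likewise for $h^{-1}$ and $W_2$.

### Thick parts

**Lemma 7.1.** *Suppose two non-commuting elements of $\Gamma$ move both $y$ and $y'$ at most $R$ in $\tilde N_i$. Then $d(y,y')$, and the distance from $y$ to the thick part, are bounded in terms of $R$.*

*Proof.* By convexity, the two elements move every point of $[y,y']$ at most $R$. By (E1) this segment is uniformly thick, so by (E2) it is within bounded distance of the thick part.

If the segment were very long, then near its midpoint both elements would be close to screw motions along it. These commute. So the commutator would move the midpoint arbitrarily little, contradicting uniform thickness. ∎

**Lemma 7.2.** *There is $R_0$ such that every thick point over a degenerate end is moved at most $R_0$ by two non-commuting elements.*

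*Proof.* Let $R$ be large. By compactness we may ignore points within $R$ of the frontier of the end. Suppose all elements moving $x$ at most $R$ lie in one maximal abelian subgroup. Move $x$ a distance $R/4$ directly away from the axis or parabolic point of that subgroup.

Along this path the displacements of nontrivial elements of the subgroup increase. By (E2), they end up uniformly large when $R$ is large. All other displacements stay at least $R/2$. So the path stays thick, and hence stays in the end. It reaches a point of large injectivity radius, contradicting (B3). ∎

Call a map *controlled* if, for each $r$, it sends pairs of points at distance at most $r$ to pairs at uniformly bounded distance. Let $\Theta_i\subset\tilde N_i$ be the thick part, with the restricted metric.

Define $q:\Theta_1\to\Theta_2$ equivariantly as follows. Over a degenerate end, take the point given by Corollary 6.4 for $R=R_0$. Over $W_1$, take $h(x)$. Then move the result a bounded distance into $\Theta_2$. This is possible by Lemma 7.1, and because $W_2$ meets only finitely many Margulis tubes.

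By Lemmas 7.1 and 7.2, the point given by Corollary 6.4 for any $R\ge R_0$ is within $C(R)$ of $q(x)$. With the derivative bound on $h$, this shows that for each $R$ there is $R'$ with
$$|g|_x\le R\ \Rightarrow\ |g|_{q(x)}\le R'\qquad(x\in\Theta_1,\ g\in\Gamma).\tag{8}$$

The map $q$ is controlled. Let $d(x,x')\le r$. If both points lie over $W_1$, use the derivative bound. If one lies over a degenerate end, then two non-commuting elements move both points at most $R_0+2r$. Now apply (8) and Lemma 7.1.

Define $q':\Theta_2\to\Theta_1$ in the same way. Then $q'q$ is at bounded distance from the identity. Over $W_1$ this follows from $h^{-1}h=\mathrm{id}$. Over a degenerate end, the two elements of Lemma 7.2 move both $x$ and $q'q(x)$ boundedly, so Lemma 7.1 applies. The same holds for $qq'$.

### Thin parts

Consider a maximal abelian subgroup of $\Gamma$ that has a thin component in at least one $\tilde N_i$. Let $T_i$ be the closure of its thin component in $\tilde N_i$, or its axis if there is no such component. Since $h$ preserves parabolics, the $T_i$ are both horoballs or both round tubes. Let $r_i\in[0,\infty]$ be their radii.

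Suppose $r_1>0$. Each $x\in\partial T_1$ is moved exactly $\varepsilon_0$ by some element of the subgroup. That element moves $q(x)$ boundedly, and it moves every point of $\partial T_2$ at least $\varepsilon_0$. By (E2), $q(x)$ is within bounded distance of $\partial T_2$.

On each $\partial T_i$, bounded ambient distance implies bounded intrinsic distance. So $q$ induces a map $\partial T_1\to\partial T_2$ that is coarsely Lipschitz for the intrinsic metrics, and under which preimages of unit balls have bounded diameter. All these constants are independent of the subgroup.

On the boundary of a tube of radius $r$, a maximal 1-separated set in an intrinsic ball of radius $R\gg e^r$ has cardinality comparable to $Re^r$. Counting such points gives $r_1\le r_2+C$. By symmetry, $|r_1-r_2|\le C$ for all tubes.

Let $\rho=\min(r_1,r_2)$. Whenever $\rho\ge1$, adjust $q$ and $q'$ boundedly and equivariantly so that they map $\partial T_1$ and $\partial T_2$ into each other. For finite $d\le\rho-1$, send the point at depth $d$ on the inward normal at $x\in\partial T_1$ to the point at depth $d$ on the inward normal at $q(x)$. Extend $q'$ in the same way.

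In both $T_i$, normal projection to depth $d$ multiplies intrinsic lengths by a factor comparable to $e^{-d}$. Hence the extended maps are controlled and are still inverse up to bounded distance. Their domains are coarsely dense in $\tilde N_1$ and $\tilde N_2$, because $|r_1-r_2|\le C$. These are geodesic spaces, so $q$ defines an equivariant quasi-isometry $\tilde N_1\to\tilde N_2$.

### Conclusion

A quasi-isometry of $\mathbb H^3$ extends to a quasiconformal homeomorphism of the sphere. Ours conjugates the two actions of $\Gamma$. Near each point of the domain of discontinuity, $q$ is at bounded distance from $h$. So the extension equals the lift of $\varphi$ there, and is conformal. By (B4), $h_*$ is induced by an isometry $J$.

It remains to check that $J$ preserves orientation. This is clear if there is a geometrically finite end. It follows from comparing degrees if the volume is finite. Otherwise there is a degenerate end. Take $o_2=Jo_1$. Then $F_s=J\circ F_s^0$, where $F_s^0$ is the natural map of the pair $(N_1,N_1)$. If $J$ reversed orientation, the defects of $F_s$ and $F_s^0$ would sum to $2(s/2)^3$ everywhere. The end has infinite volume, so this contradicts Theorem B applied to both pairs. ∎
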